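\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{{\bf Proof:\ }}{\hfill$\Box$\medskip}
\newcommand{\npf}{\hfill$\Box$\medskip}
\newcommand{\F}{{\mathbb F}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\ob}{\overline{\omega}}

\begin{document}

\title{Finding heaviest $H$-subgraphs for all pairs faster:\\
maximum witnesses in $O(n^{2.482})$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given an $n$-vertex graph with real vertex weights and a fixed graph $H$, the \emph{all pairs} MAX $H$-SUBGRAPH problem asks for a heaviest induced copy of $H$ through each pair of vertices. When $H$ is a triangle, this amounts to finding the maximum witnesses of a Boolean matrix product. The best known running time is $n^{2.5+o(1)}$, and the method behind it cannot go below $n^{2.5}$ however fast matrices are multiplied.

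We give a deterministic $O(n^{2.482})$ time algorithm for maximum witnesses, and hence for the all pairs problem for every $H$ with three vertices. More generally, after $O(n^{2.482})$ preprocessing, the witnesses of any entry that lie in any given interval can be counted in $O(n^{0.482})$ time. The algorithm combines inclusion-exclusion over subcubes, local decoding of Reed--Muller codes, and the recent bounds for rectangular matrix multiplication.

For larger $H$ we solve the weighted all pairs problem with the exponent of the classical algorithm for detecting one unweighted copy. For $4$, $5$ and $6$ vertices the exponents are $3.125$, $4$ and $4.5$, up to an arbitrarily small $\varepsilon$.
\end{abstract}

\section{Introduction}

Searching a large graph for a small pattern is one of the oldest uses of fast matrix multiplication. Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix, and let $\omega=\omega(1,1,1)$. An induced copy of a fixed graph $H$ with $a+b+c$ vertices can be detected in $O(n^{\omega(a,b,c)+\varepsilon})$ time for every $\varepsilon>0$ \cite{EG04,NP85}.

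This paper deals with graphs whose vertices carry real weights, where a subgraph weighs as much as its vertices together. Vassilevska, Williams and Yuster \cite{VWY} studied the \emph{all pairs} MAX $H$-SUBGRAPH problem: for each pair of vertices, report a heaviest induced copy of $H$ that contains the pair. Their main theorem solves it in $O(n^{t(\omega,h)})$ time, where $h$ is the number of vertices of $H$ and $t(\omega,h)<h$ is explicit. For instance, $t(\omega,3)=2+1/(4-\omega)$. Soon afterwards, Czumaj and Lingas \cite{CL09} showed that a \emph{single} heaviest triangle can be found in $O(n^{\omega+\varepsilon})$ time; see also \cite{AF26}. Their method does not give a heaviest triangle for all pairs.

Our main result improves the theorem of \cite{VWY}. All our algorithms are deterministic. They use words of $O(\log n)$ bits, and touch the real weights only through additions and comparisons.

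\begin{theorem}\label{t-main}
Fix a graph $H$ with $h\ge 3$ vertices. On $n$-vertex graphs with real vertex weights, the all pairs MAX $H$-SUBGRAPH problem can be solved
\begin{itemize}
\item[(i)] in $O(n^{2.482})$ time, if $h=3$;
\item[(ii)] in $O(n^{\omega(a,b,c)+\varepsilon})$ time, if $h\ge4$, for every $\varepsilon>0$ and all positive integers $a,b,c$ with $a+b+c=h$ and $a\ge 2$.
\end{itemize}
\end{theorem}

Part (i) is the principal contribution, and it is really a statement about Boolean matrices. A \emph{witness} for the entry $(i,j)$ of the product of two $n\times n$ 0-1 matrices $A,B$ is an index $k$ with $A[i,k]=B[k,j]=1$. If the vertices are numbered by increasing weight, the heaviest triangle on an edge is given by a maximum witness. Kowaluk and Lingas \cite{KL05} find all maximum witnesses by cutting the inner index into blocks of length $D$, multiplying block by block, and scanning one block for each entry. With rectangular multiplication \cite{CKL07} this takes $n^{2+\mu+o(1)}$ time, where $\omega(1,\mu,1)=1+2\mu$. The exponent was $2.575$ when \cite{VWY} appeared, and progress in matrix multiplication lowered it to $2.5275$ \cite{ADV25}. Following OpenAI's proof that $\omega\le 9/4$ \cite{OAI26}, Uzna\'nski \cite{Uz26} showed that $\omega(1,\frac12,1)=2$ and deduced an $n^{2.5+o(1)}$ bound for maximum witnesses. To our knowledge this is the best previous bound.

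The blocking method can go no further. It writes down $n^3/D$ entries and scans $n^2D$ indices, so it needs $n^{2.5}$ time even if multiplication is free. We pass this barrier by storing each block product in a compressed form, from which one entry can be recovered polynomially faster than by a scan.

\begin{theorem}\label{t-witness}
Two $n\times n$ 0-1 matrices can be preprocessed in $O(n^{2.482})$ time so that each of the following queries takes $O(n^{0.482})$ time.
\begin{itemize}
\item[(a)] Given $i,j$ and an interval, count the witnesses for $(i,j)$ in the interval.
\item[(b)] Given $i,j$ and $\nu$, return the $\nu$th largest witness for $(i,j)$, if there is one.
\end{itemize}
In particular, all maximum witnesses can be found in $O(n^{2.482})$ time.
\end{theorem}

The first open problem of \cite{VWY} asks whether the exponent $t(\omega,3)$ can be improved. Our exponent is below $t(\omega,3)$, and below its rectangular refinement $2+\mu$, whatever the true values of $\omega$ and $\mu$ may be.

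The work closest to Theorem \ref{t-witness} is that of Alman and Vassilevska Williams \cite{AV26} on 3SUM and APSP. They preprocess an $n\times D$ by $D\times n$ product in truly subquadratic time and then return any entry in time polynomially less than $D$, provided that $D\le n^{0.12}$. Majdoddin \cite{Ma26} treats thin products up to $D\le n^{0.172}$. From \cite{AV26} we take the idea of dividing the multiplications of a bilinear algorithm into some that are done in advance and some that are left to the query. Amortizing over a batch of thin products, with help from rectangular multiplication, appears in \cite{BZ26}. Maximum witnesses require $D$ on both sides of $\sqrt n$, and our construction for this range is different.

It has two ingredients. The first is an inclusion-exclusion form of the tensor powers of an identity of Strassen \cite{St87}, in place of the identity of Sch\"onhage used in \cite{AV26}. It computes many matrix-vector products that all read the same left input. The second makes these products independent. That a shared input can be separated at little cost is a key discovery of \cite[Proposition 3.1]{OAI26}; see also \cite[Appendix C]{Uz26}. That separation makes polynomially many copies of the computation and recovers each output from all of them, which is too slow for our queries. We give a separation in which an output depends on only $n^{o(1)}$ copies. It uses the classical decoding of low degree polynomials along lines \cite{BF90}.

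Part (ii) of Theorem \ref{t-main} is much simpler. It extends the recursion of Czumaj and Lingas \cite{CL09} so that each vertex has its own weight threshold. For a fair comparison, the algorithm of \cite{VWY} should be run with the bounds of \cite{Uz26}. Its exponent is then the least value of $\max\{b-\rho+\omega(a,\rho,c),\,a+c+\rho\}$ over $a+b+c=h$ and $0\le\rho\le b$. Omitting $\varepsilon$, the exponents are as follows.
\begin{center}
\begin{tabular}{l|cccc}
 & $h=3$ & $h=4$ & $h=5$ & $h=6$\\ \hline
\cite{VWY} with the bounds of \cite{Uz26} & $2.5$ & $3.208$ & $4.094$ & $5$\\
Theorem \ref{t-main} & $2.482$ & $3.125$ & $4$ & $4.5$
\end{tabular}
\end{center}
A refutation of the $k$-Clique hypothesis has recently been announced (see the references of \cite{JMN26}). We have not examined its consequences for weighted problems, and we claim no record for large $h$.

Section 2 constructs the compressed representation of a batch of matrix products. Section 3 uses it to prove Theorem \ref{t-witness}. Theorem \ref{t-main} and some further consequences are proved in Section 4, and Section 5 lists open problems.

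\section{Compressed matrix products}

Logarithms are to base $2$, and $[L]=\{1,\ldots,L\}$. The only recent result on which our proofs depend is the following.

\begin{theorem}[Uzna\'nski {\cite[Theorem 1.1]{Uz26}}]\label{t-rect}
Over every field of characteristic zero, for all real $a,b,c>0$,
\[
\omega(a,b,c)\le\ob(a,b,c):=\frac{a+b+c}{2}+\frac14\left(\frac{ab}{c}+\frac{ac}{b}+\frac{bc}{a}\right).
\]
\end{theorem}
For $a\ge b\ge c$ and $c\le ab/(a+b)$, the bound stated in \cite{Uz26} is $a+b$. This implies the form above, since
\begin{equation}\label{e-ob}
\ob(a,b,c)=a+b+\frac{(c(a+b)-ab)^2}{4abc}.
\end{equation}
For a fixed shape and a fixed $\varepsilon>0$, the running time $O(n^{\omega(a,b,c)+\varepsilon})$ is attained by recursion on one bilinear identity with rational coefficients. The same algorithm therefore works over $\F_p$ for every sufficiently large prime $p\le n^{O(1)}$. We write $M(n_1,n_2,n_3)$ for a bound on the time to multiply an $n_1\times n_2$ matrix by an $n_2\times n_3$ matrix over such fields. Integer products of 0-1 matrices are obtained by taking $p$ larger than the inner dimension.

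Throughout this section $\ell$ is a positive integer, $L=7\ell$, $m=2\ell$, and $t$ is an integer with $0\le t<m$. Let $\cQ$ be the family of all $m$-subsets of $[L]$, and put
\[
K=|\cQ|=\binom{L}{m},\qquad
q=\sum_{j\le t}\binom mj,\qquad
s=\sum_{j<m-t}\binom Lj2^{L-j}.
\]
Since $(3/2)^7<21=\binom72<2^5$ and $K\ge\binom72^\ell$, we have
\begin{equation}\label{e-sizes}
(3/2)^L\le K\qquad\mbox{and}\qquad (3/2)^L\le 2^{L-m}.
\end{equation}

\subsection{Products that share their left input}

Let $f:\{0,1\}^L\to\F_p$ be a function, and let $g=(g_Q)_{Q\in\cQ}$ be a family of functions $g_Q:\{0,1\}^Q\to\F_p$. Given $Q$, a string $x$ indexed by $[L]\setminus Q$ and a string $y$ indexed by $Q$, we write $(x,y)$ for the combined string indexed by $[L]$. Each $Q$ thus arranges the same array $f$ as a $2^{L-m}\times2^m$ matrix. We are interested in the product of this matrix with the vector $g_Q$.

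A string $z\in\{0,1,*\}^L$ describes a subcube of $\{0,1\}^L$. Let $\sigma(z)$ be its number of stars, and call $z$ \emph{small} if $\sigma(z)<m-t$. There are exactly $s$ small strings. Define
\[
\hat f(z)=\sum_{u\ \mathrm{in\ the\ subcube}\ z}f(u),\qquad
\hat g(z)=\sum_{Q\in\cQ:\ z\ \mathrm{has\ no\ star\ in}\ Q}g_Q(z|_Q).
\]
For $U\subseteq Q$, let $1_U\in\{1,*\}^Q$ have ones on $U$ and stars on $Q\setminus U$.

\begin{lemma}\label{l-cube}
For every $g$ there are elements $\gamma(Q,x,U)\in\F_p$, indexed by $Q\in\cQ$, $x\in\{0,1\}^{[L]\setminus Q}$ and $U\subseteq Q$ with $|U|\le t$, such that for all $f$, $Q$ and $x$,
\begin{align}
\sum_{y\in\{0,1\}^Q}f(x,y)\,g_Q(y)
={}&\sum_{\substack{y\in\{0,1,*\}^Q\\ (x,y)\ \mathrm{small}}}(-1)^{\sigma(x,y)}\hat f(x,y)\,\hat g(x,y)\nonumber\\
&+\sum_{U\subseteq Q,\ |U|\le t}\hat f(x,1_U)\,\gamma(Q,x,U).\label{e-cube}
\end{align}
The table $\hat f$ can be computed from $f$ in $L^{O(1)}3^L$ operations. The tables $\hat g$ and $\gamma$ can be computed from $g$ in $L^{O(1)}K2^L$ operations.
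\end{lemma}
\begin{proof}
For $u\in\{0,1\}^L$ and $T\subseteq[L]$, let $u^T$ be $u$ with the positions in $T$ replaced by stars. For every $Q\in\cQ$,
\begin{equation}\label{e-ie}
\sum_{T\subseteq Q}(-1)^{|T|}\hat g(u^T)
=\sum_{Q'\in\cQ}g_{Q'}(u|_{Q'})\sum_{T\subseteq Q\setminus Q'}(-1)^{|T|}
=g_Q(u|_Q).
\end{equation}
Indeed, the inner sum vanishes unless $Q\subseteq Q'$, and the two sets have the same size.

Put $u=(x,y)$ in (\ref{e-ie}), multiply by $f(x,y)$, and sum over $y\in\{0,1\}^Q$. For each $T$ with $|T|<m-t$, group together the points $u$ with the same $u^T$. Each group is a full subcube, so these terms form the first sum on the right of (\ref{e-cube}). The other terms add up to $\sum_yf(x,y)R_Q(x,y)$, where
\[
R_Q(u)=\sum_{T\subseteq Q,\ |T|\ge m-t}(-1)^{|T|}\hat g(u^T).
\]
For fixed $x$, the summand for $T$ depends only on the coordinates of $y$ in $Q\setminus T$, and there are at most $t$ of them. Hence the multilinear polynomial representing $y\mapsto R_Q(x,y)$ has degree at most $t$. Define $\gamma$ by
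\[
R_Q(x,y)=\sum_{U\subseteq Q,\ |U|\le t}\gamma(Q,x,U)\prod_{i\in U}y_i .
\]
As $\sum_yf(x,y)\prod_{i\in U}y_i=\hat f(x,1_U)$, identity (\ref{e-cube}) follows.

We compute the tables by Yates's method, making one pass for each position $i\in[L]$. For $\hat f$, start with $f$, extended by zeros. Pass $i$ sets each entry with a star in position $i$ to the sum of the two entries with $0$ and $1$ there. For $\hat g$, start with the table that holds $g_Q(z|_Q)$ if the non-star positions of $z$ form a set $Q\in\cQ$, and holds $0$ otherwise. Pass $i$ adds each entry with a star in position $i$ to the two entries with $0$ and $1$ there. Both computations take $L^{O(1)}3^L$ operations, and $3^L\le K2^L$ by (\ref{e-sizes}).

For fixed $u$, the values $R_Q(u)$ are sums over subsets, which we compute by the trimmed transform of \cite{BHKK10}. Keep a table on the at most $(m+1)K$ sets $T$ of size at most $m$. It initially holds $(-1)^{|T|}\hat g(u^T)$ if $|T|\ge m-t$, and $0$ otherwise. Pass $i$ adds the entry of $T\setminus\{i\}$ to the entry of $T$, for each $T\ni i$. At the end the entry of $Q$ is $R_Q(u)$. Over all $u$ this takes $L^{O(1)}K2^L$ operations. Finally, for each of the $K2^{L-m}$ pairs $(Q,x)$, M\"obius inversion on $\{0,1\}^Q$ gives the coefficients $\gamma(Q,x,U)$ in $L^{O(1)}2^m$ operations.
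\end{proof}

The first sum on the right of (\ref{e-cube}) draws on a pool of $s$ products that is common to all $K2^{L-m}$ pairs $(Q,x)$. The second sum has only $q$ terms, compared with $2^m$ on the left. We shall choose $t$ so that both $s/(K2^{L-m})$ and $q/2^m$ are exponentially small in $L$.

\subsection{Independent products}

We now pass from $K$ matrix-vector products with a common left input to $K$ unrelated matrix products.

\begin{lemma}\label{l-batch}
Let $n$ and $D$ be powers of two with $L=\Theta(\log n)$, $2^L\le n$ and $2^m\le D\le n$. For each $Q\in\cQ$ let $A_Q$ be an $n\times D$ and $B_Q$ a $D\times n$ 0-1 matrix. These matrices can be preprocessed in time
\begin{equation}\label{e-pre}
n^{o(1)}\cdot K\left(nD\,2^{L-m}+s\cdot M\!\left(\frac{n}{2^{L-m}},\frac{D}{2^m},\left\lceil\frac nK\right\rceil\right)\right)
\end{equation}
so that any entry of any of the integer products $A_QB_Q$ can be computed in time
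\begin{equation}\label{e-query}
n^{o(1)}\left(3^m+qD/2^m\right).
\end{equation}
\end{lemma}
\begin{proof}
Let $r=\lceil\sqrt{\log n}\,\rceil$ and $d=\lceil K^{1/r}\rceil$. Since $(3/2)^L\le K\le2^L$, we have $d=2^{\Theta(\sqrt{\log n})}$. For large $n$ there are therefore more than $\log n$ primes $p$ with $rd<p\le2rd$, and a sieve finds them. The entries of $A_QB_Q$ lie between $0$ and $n$. By the Chinese remainder theorem it suffices, at the cost of a polylogarithmic factor, to compute them modulo one such prime $p$. Note that
\[
p=n^{o(1)},\qquad K\le d^r\le p^r\le(4r)^rK=Kn^{o(1)}.
\]

{\em Indexing.} Index the rows of $A_Q$ by pairs $(I,x)$ with $I\in[n/2^{L-m}]$ and $x\in\{0,1\}^{[L]\setminus Q}$. Index the columns of $A_Q$ and the rows of $B_Q$ by pairs $(C,y)$ with $C\in[D/2^m]$ and $y\in\{0,1\}^Q$. After padding with zero columns, index the columns of $B_Q$ by pairs $(J,v)$, where $v\in\F_p^r$ and $J$ takes $\lceil n/p^r\rceil\le\lceil n/K\rceil$ values.

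{\em Encoding.} Assign to the sets $Q\in\cQ$ distinct points $\alpha_Q$ of the grid $[d]^r\subseteq\F_p^r$. For each $I$, $C$ and $u\in\{0,1\}^L$, let $\Phi^{I,C}_u$ be the polynomial in $r$ variables over $\F_p$, of degree less than $d$ in each variable, that satisfies
\[
\Phi_u^{I,C}(\alpha_Q)=A_Q[(I,u|_{[L]\setminus Q}),(C,u|_Q)]\qquad\mbox{for all }Q\in\cQ
\]
and vanishes on the rest of the grid. For $\pi\in\F_p^r$ and $\tau\in\F_p\setminus\{0\}$, define a function $f^{I,C,\pi}$ and a family $g^{C,J,\pi,\tau}$ by
\[
f^{I,C,\pi}(u)=\Phi^{I,C}_u(\pi),\qquad
g_Q^{C,J,\pi,\tau}(y)=B_Q\bigl[(C,y),(J,\tau^{-1}(\pi-\alpha_Q))\bigr].
\]

Fix $Q$, a row $(I,x)$ and a column $(J,v)$, and write $\pi_\tau=\alpha_Q+\tau v$. We claim that, in $\F_p$,
\begin{equation}\label{e-line}
(A_QB_Q)[(I,x),(J,v)]=-\sum_{\tau\ne0}\ \sum_C\sum_{y\in\{0,1\}^Q}f^{I,C,\pi_\tau}(x,y)\;g_Q^{C,J,\pi_\tau,\tau}(y).
\end{equation}
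The second factor equals $B_Q[(C,y),(J,v)]$ for every $\tau\neq0$. The first factor is a polynomial in $\tau$ of degree at most $r(d-1)<p-1$, so its values over all of $\F_p$ sum to zero. Its sum over $\tau\ne0$ is thus minus its value at $\tau=0$, namely $-A_Q[(I,x),(C,y)]$. This proves (\ref{e-line}).

{\em Preprocessing.} Use Lemma \ref{l-cube} to compute and store all the tables $\hat f^{I,C,\pi}$, $\hat g^{C,J,\pi,\tau}$ and $\gamma^{C,J,\pi,\tau}$. Then, for every $\pi$, every $\tau\ne0$ and every small string $z$, compute and store the matrix
\[
S^{\pi,\tau,z}[I,J]=\sum_C\hat f^{I,C,\pi}(z)\;\hat g^{C,J,\pi,\tau}(z).
\]

We bound the three costs in turn. The values of one polynomial $\Phi^{I,C}_u$ are extended from the grid to $\F_p^r$, one variable at a time, in $rp^{r+O(1)}=Kn^{o(1)}$ operations. There are $nD/2^L$ pairs $(I,C)$ and $Kn^{o(1)}$ points $\pi$. Hence all the functions $f$ and tables $\hat f$ cost $KnD(3/2)^Ln^{o(1)}$, which is within (\ref{e-pre}) by (\ref{e-sizes}).

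The number of tuples $(C,J,\pi,\tau)$ is at most $(D/2^m)\lceil n/K\rceil p^{r+1}=(nD/2^m)n^{o(1)}$. Each costs $K2^Ln^{o(1)}$, for a total of $KnD2^{L-m}n^{o(1)}$.

There are at most $p^{r+1}s=Ksn^{o(1)}$ triples $(\pi,\tau,z)$. For each of them, $S^{\pi,\tau,z}$ is the product of a matrix indexed by $(I,C)$ and a matrix indexed by $(C,J)$. This gives the second term of (\ref{e-pre}).

{\em Queries.} Apply (\ref{e-cube}) to the innermost sum in (\ref{e-line}). The requested entry equals
\begin{align*}
&-\sum_{\tau\ne0}\ \sum_{\substack{y\in\{0,1,*\}^Q\\ (x,y)\ \mathrm{small}}}(-1)^{\sigma(x,y)}\,S^{\pi_\tau,\tau,(x,y)}[I,J]\\
&-\sum_{\tau\ne0}\ \sum_C\ \sum_{U\subseteq Q,\ |U|\le t}\hat f^{I,C,\pi_\tau}(x,1_U)\;\gamma^{C,J,\pi_\tau,\tau}(Q,x,U).
\end{align*}
All the table entries in this expression have been stored. The first line has at most $p3^m$ terms and the second at most $pqD/2^m$, which proves (\ref{e-query}).
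\end{proof}

\section{Maximum witnesses}

We apply Lemma \ref{l-batch} to blocks of the inner index, at every scale close to $\sqrt n$. Longer blocks are multiplied outright, and shorter ones are scanned.

\medskip\noindent
{\bf Proof of Theorem \ref{t-witness}:}\,
By padding with zeros we may assume that $n$ is a large power of two. Define the \emph{prefix counts}
\[
N(i,j,k)=\sum_{k'\le k}A[i,k']B[k',j].
\]
A query of type (a) is a difference of two prefix counts. A query of type (b) is answered by binary search with $O(\log n)$ prefix counts. So it suffices to return a prefix count in $n^{0.4819+o(1)}$ time, after $n^{2.4819+o(1)}$ preprocessing.

For a power of two $D$, cut $[n]$ into $n/D$ consecutive intervals of length $D$, the \emph{$D$-blocks}. The \emph{product} of a block is the product of the corresponding $n\times D$ submatrix of $A$ and $D\times n$ submatrix of $B$. Let $D_1$ be the least power of two exceeding $n^{0.519}$. Call a power of two $D$ \emph{intermediate} if $n^{0.4819}\le D\le n^{0.519}$. By the binary expansion of $k$, the set $[k]$ is a disjoint union of an initial run of $D_1$-blocks, at most one $D$-block for each intermediate $D$, and fewer than $2n^{0.4819}$ further indices. A query scans these last indices directly.

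We compute the products of all $D_1$-blocks and store their running sums. Since $\ob(1,\rho,1)=1+\rho+1/(4\rho)$, Theorem \ref{t-rect} shows that this takes time
\[
O\bigl(n^{2+1/(4\cdot0.519)+\varepsilon}\bigr)\le O(n^{2.4818})
\]
for small $\varepsilon$. The initial run then costs one lookup.

It remains to provide the entries of the products of the $D$-blocks, for each of the $O(\log n)$ intermediate values $D=n^\rho$. Choose
\[
\ell=\lfloor0.0795\log n\rfloor,\qquad
\theta=0.706\,(0.5678-\rho),\qquad
t=\lfloor\theta\log n\rfloor .
\]
Then $2^L=\Theta(n^{0.5565})$, $2^m=\Theta(n^{0.159})$ and $2^{L-m}=\Theta(n^{0.3975})$. Also $0.03<\theta<0.07$, so $0\le t<m$ and the hypotheses of Lemma \ref{l-batch} hold. By Stirling's formula $K=n^{\kappa+o(1)}$, where
\[
\kappa=0.0795\,\log\frac{7^7}{2^2\,5^5}=0.48032\ldots
\]
Thus, for large $n$, we have $\lceil n/K\rceil\le n^{0.5197}$ and $K\le n^{0.481}\le n/D$. Divide the $D$-blocks into at most $2n/(DK)$ batches of $K$ blocks, filling up the last batch with zero matrices, and apply Lemma \ref{l-batch} to each batch.

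Consider first the query time. We have
\[
q\le\sum_{j=0}^m\binom mj\Bigl(\frac38\Bigr)^{j-t}=\Bigl(\frac{11}8\Bigr)^m\Bigl(\frac83\Bigr)^t\le n^{0.0731}\cdot n^{0.5678-\rho},
\]
because $0.159\log(11/8)<0.0731$ and $0.706\log(8/3)<1$. Therefore $qD/2^m=O(n^{0.4819})$. As $3^m\le n^{0.26}$, the bound (\ref{e-query}) is $n^{0.4819+o(1)}$.

For the preprocessing time, we have
\[
s\le\sum_{j=0}^L\binom Lj2^{L-j}\,2^{m-t-j}=\Bigl(\frac52\Bigr)^L2^{m-t}=O(n^{0.8947-\theta}),
\]
because $0.5565\log(5/2)+0.159<0.8947$. Summing (\ref{e-pre}) over the batches gives
\begin{equation}\label{e-total}
n^{o(1)}\Bigl(n^{2.3975}+n^{1.8947-\rho-\theta}\,M\bigl(n^{0.6025},n^{\rho-0.159},n^{0.5197}\bigr)\Bigr).
\end{equation}
For fixed $\rho$, Theorem \ref{t-rect} bounds the exponent of the second term by
\[
E(\rho)=1.8947-\rho-\theta+\ob(0.6025,\,0.5197,\,\rho-0.159),
\]
where we used the symmetry of $\ob$. Now $\theta$ is affine in $\rho$, and $\ob(a,b,c)$ is an affine function of $c$ plus $ab/(4c)$. Hence $E$ is convex, and its maximum on $[0.4819,0.519]$ is attained at an endpoint. From (\ref{e-ob}), with $a+b=1.1222$ and $ab=0.31311925$, we get the following values.
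\begin{center}
\begin{tabular}{c|ccc}
$\rho$ & $\theta$ & $\ob(0.6025,0.5197,\rho-0.159)$ & $E(\rho)$\\ \hline
$0.4819$ & $>0.06064$ & $<1.12820$ & $<2.48036$\\
$0.519$ & $>0.03445$ & $<1.14052$ & $<2.48177$
\end{tabular}
\end{center}
So $E(\rho)<2.4818$ on the whole interval.

The value of $\rho$ varies with $n$, while Theorem \ref{t-rect} concerns fixed shapes. To deal with this, round the middle exponent in (\ref{e-total}) up to a fixed, sufficiently fine grid. By uniform continuity of $\ob$ on the range in question, finitely many multiplication algorithms then serve for all $\rho$, with a loss of at most $10^{-4}$ in the exponent. Hence (\ref{e-total}) is at most $n^{2.4819+o(1)}$ for every intermediate $D$, as required. \npf

\section{Heaviest $H$-subgraphs for all pairs}

Three-vertex patterns will follow at once from Theorem \ref{t-witness}. For larger patterns we use the reduction of \cite{NP85} to triangles whose vertices are tuples, and we place both prescribed vertices in the \emph{same} tuple. We then need a heaviest triangle only through each vertex of one class, rather than through each edge. The next lemma finds these by adapting the recursion of \cite{CL09}.

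\begin{lemma}\label{l-nodes}
Fix positive integers $a,b,c$ and $\varepsilon>0$, and let $n$ be a power of two. Consider a tripartite graph with classes $X,Y,Z$ of sizes $n^a,n^b,n^c$, and with weights $w:Y\cup Z\to\R$. In $O(n^{\omega(a,b,c)+\varepsilon})$ time one can find, for every $x\in X$ that lies in a triangle, a triangle $xyz$ maximizing $w(y)+w(z)$.
\end{lemma}
\begin{proof}
Let $\lambda=\max\{a+b,a+c,b+c\}$, and recall that $\lambda\le\omega(a,b,c)$. Sort $Y$ and $Z$ by nondecreasing weight. Then sort $Y\times Z$ by $w(y)+w(z)$, breaking ties lexicographically by the positions of $y$ and $z$. This takes $O(n^{b+c}\log n)$ time. The position $\mathrm{rk}(y,z)$ of a pair in this order increases with the position of $y$ and with that of $z$. For each $x$ we want the pair of largest rank that forms a triangle with $x$.

Running a binary search for all $x$ simultaneously reduces this to $O(\log n)$ instances of the following task. Given an integer threshold $\beta(x)$ for every $x$, mark those $x$ that lie in a triangle $xyz$ with $\mathrm{rk}(y,z)\ge\beta(x)$.

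Sort $X$ by nonincreasing threshold. Call a triple $(x,y,z)$ \emph{good} if $\mathrm{rk}(y,z)\ge\beta(x)$, whether or not it is a triangle. A good triple stays good if any of its members is replaced by a later one. For $0\le j\le\log n$, cut $X$, $Y$ and $Z$ into $2^{ja}$, $2^{jb}$ and $2^{jc}$ equal intervals, respectively. A \emph{box of level $j$} is a product $X'\times Y'\times Z'$ of three such intervals. It is \emph{full} if all its triples are good, \emph{empty} if none is, and \emph{mixed} otherwise. Its two extreme corners tell which case holds.

We process boxes recursively, starting from the box of level $0$. An empty box is discarded. A mixed box is replaced by its $2^{a+b+c}$ sub-boxes of the next level. In a full box we multiply the adjacency matrices of $X'\times Y'$ and $Y'\times Z'$, compare the result with the edges between $X'$ and $Z'$, and mark every $x\in X'$ that lies in a triangle of the box. A box of level $\log n$ is a single triple and is never mixed. So the full boxes that we reach partition the good triples, and the marks are correct.

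Number the intervals of level $j$ in order. If the box $(i_1,i_2,i_3)$ contains a good triple, then the box $(i_1+e,i_2+e,i_3+e)$ is full for every $e\ge1$ for which it exists. Each diagonal in direction $(1,1,1)$ therefore contains at most one mixed box. Every diagonal begins with a box having some index equal to $1$, so there are at most $3\cdot2^{j\lambda}$ diagonals. It follows that $O(2^{j\lambda})$ boxes are processed at level $j$, at a total cost of
\[
O\bigl(2^{j\lambda}(n/2^j)^{\omega(a,b,c)+\varepsilon/2}\bigr)\le O\bigl(n^{\omega(a,b,c)+\varepsilon/2}\bigr).
\]
The levels and the binary search contribute a further factor of $O(\log^2n)$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{t-main}:}\,
Let $G=(V,E)$ be the input graph. We try each of the $h!$ labelings of the vertices of $H$ by $[h]$. For a fixed labeling, call an assignment of vertices of $G$ to some of the labels \emph{consistent} if the vertices are distinct, and two of them are adjacent in $G$ exactly when their labels are adjacent in $H$. It suffices to find, for all $u,v\in V$, a heaviest consistent assignment to all of $[h]$ that gives $u$ to label $1$ and $v$ to label $2$. The answer for the pair is the best of these over all labelings.

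Suppose that $h=3$. Number the vertices by nondecreasing weight. Let $A[u,k]=1$ if giving $u,k$ to the labels $1,3$ is consistent, and let $B[k,v]=1$ if giving $k,v$ to the labels $3,2$ is consistent. All other entries are $0$. If giving $u,v$ to the labels $1,2$ is consistent, then the vertices that complete the assignment are exactly the witnesses for $(u,v)$, and the maximum witness is a heaviest one. Part (i) now follows from Theorem \ref{t-witness}.

Suppose that $h\ge4$. Let $X=V^a$, $Y=V^b$ and $Z=V^c$ be the sets of assignments to the first $a$, the next $b$ and the last $c$ labels. The weight of a tuple is the sum of the weights of its entries. Join two tuples from different classes if their union is consistent. Pad the classes with isolated vertices, so that $n$ may be taken to be a power of two. Consistency is a condition on pairs of labels, so the triangles are exactly the consistent assignments to $[h]$. Lemma \ref{l-nodes} gives a heaviest completion of every $x\in X$ that has one. As $a\ge2$, the tuple $x$ determines the vertices given to the labels $1$ and $2$. One pass over $X$ then finds the best assignment for every pair $u,v$, proving part (ii). \npf

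Theorem \ref{t-witness} gives more than maximum witnesses. For example, it also improves the triangle case of the weight interval problem considered in \cite{VWY}, and strengthens it from deciding to counting.

\begin{corollary}\label{c-interval}
Let $G$ be an $n$-vertex graph with real vertex weights, in which every edge $uv$ is given its own real interval $I_{uv}$. In $O(n^{2.482})$ time one can count, for every edge $uv$, the triangles on $uv$ whose weight lies in $I_{uv}$.
\end{corollary}
\begin{proof}
Number the vertices by nondecreasing weight $w$, and let $A=B$ be the adjacency matrix. The indices $k$ with $w(u)+w(v)+w(k)\in I_{uv}$ form an interval, which binary search locates. One query of type (a) for each edge completes the task.
\end{proof}

\section{Concluding remarks and open problems}

We have shown that $n^{2.5}$ is not the complexity of maximum witnesses, nor of finding a heaviest triangle on every edge. We do not expect $2.482$ to be the right exponent either, and the factors hidden in our bound are very large. Three questions seem natural.\\
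(i) Can maximum witnesses be computed in $n^{\omega+o(1)}$ time? This would remove the condition $a\ge2$ from Theorem \ref{t-main}(ii) and extend it to $h=3$.\\
(ii) Is there an identity with a better trade-off between $s$ and $q$ than that of Lemma \ref{l-cube}? The separation step (\ref{e-line}) does not depend on which identity is used.\\
(iii) Can compressed products speed up the dominance product or the detection of monochromatic triangles, two other problems raised in \cite{VWY}?

\end{document}
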